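\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{ques}{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand\PP{\mathbb{P}} \newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}} \newcommand\CC{\mathbb{C}}
\newcommand\qb{\overline{\mathbb{Q}}}
\newcommand\hh{\widehat{h}}
\newcommand\EE{\mathcal{E}} \newcommand\VV{\mathcal{V}}
\newcommand\OO{\mathcal{O}}
\newcommand\ord{\operatorname{ord}}

\begin{document}

\title[Bounded height in pencils of abelian varieties]{Bounded height in certain pencils of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Consider the curves $y^2=x^6+x+t$, embedded in their Jacobians, and the difference $\sigma(t)$ of the two points at infinity. We show that the algebraic numbers $t$ for which some multiple $n\sigma(t)$ with $n>3$ lies on the curve form a set of bounded height. We also prove a bounded height theorem for the intersection of a moving subvariety of a constant abelian variety with a finitely generated group of sections. These results answer the hyperelliptic and the constant elliptic questions of Amoroso, Masser and Zannier. As a byproduct, we determine the degrees of the partial quotients of $\sqrt{x^6+x+t}$ for all $t$ of large height.
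\end{abstract}

\maketitle

\section{Introduction}\label{intr}

Our ground field is $\qb$, and $h$ denotes the absolute logarithmic Weil height. Take an abelian scheme without fixed part over a curve, together with a section of infinite order. Silverman proved that the parameters at which the section becomes torsion form a set of bounded height (\cite[Theorem C]{Si83}; see \cite{BMZ99} for tori).

It is natural to replace the zero section by an arbitrary subvariety. The group law then gives no direct control on heights. For tori, this problem was solved by Amoroso, Masser and Zannier \cite[Theorem 1.2]{AMZ17}, extending a result of Beukers \cite{Be97} on the equation $t^n+(1-t)^n=1$. They left the abelian case open and singled out the following family. Let $X_t$ be the curve
\[ y^2=f(x)=x^6+x+t, \]
where we exclude the five values of $t$ for which it is singular. Let $\infty_\pm$ be its points at infinity, at which $y/x^3=\pm1$, and put $\sigma(t)=[\infty_+-\infty_-]$. We embed $X_t$ in its Jacobian by $R\mapsto[\infty_+-R]$. Then $n\sigma(t)\in X_t$ for all $t$ when $n\in\{-2,0,1,3\}$.

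\begin{ques}[{\cite[Section 2.3]{AMZ17}}] Is the set of $t\in\qb$ such that $n\sigma(t)\in X_t$ for some $n>3$ a set of bounded height?
\end{ques}

Masser and Zannier \cite{MZ15} showed that $\sigma(t)$ is torsion for only finitely many $t$. In the appendix to \cite{MZ15}, Flynn obtained congruence conditions which imply that the set in the question has infinite complement in $\qb$. Our first result is an affirmative answer.

\begin{theorem}\label{hyp} The set
\[ \{t\in\qb : n\sigma(t)\in X_t \text{ for some integer } n\notin\{-2,0,1,3\}\} \]
is a set of bounded height.
\end{theorem}

\begin{corollary}\label{cf} Let $[a_0,a_1,a_2,\dots]$ be the continued fraction of $\sqrt{x^6+x+t}$ in $\qb((1/x))$. For all $t\in\qb$ outside a set of bounded height, $\deg a_i=1$ for every $i\geq2$. In particular, this holds for all but finitely many $t$ of any given degree over $\QQ$.
\end{corollary}

The proof of Theorem \ref{hyp} applies Vojta's method (\cite{Vo91, Bo90}) to two points of $X_t$: the hypothetical solution, and the point $P=(-t,t^3)$, which is present for every $t$. Thus $P$ serves as an anchor in the sense of Bombieri \cite{Bo82}. Its height is only a fixed multiple of the height of the curve, so the outcome depends on the constants. We gain enough from three sources. The hyperelliptic involution gives a second point in Dyson's lemma. An interpolation determinant, as in \cite{La94}, replaces the largest order of vanishing by the average one. Finally, the singular fibres lower the height of the space of auxiliary functions. We detect this with weights modelled on Zhang's admissible metrics \cite{Zh93}.

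In the same section of \cite{AMZ17}, the authors ask for a ``constant elliptic'' analogue of their theorem. We obtain one for every constant abelian variety. Let $C$ be a smooth projective curve and $A$ an abelian variety. A group $\Gamma$ of morphisms $C\to A$ is \textit{constant-free} if, for each abelian subvariety $B\subset A$, the image of $\Gamma$ modulo $B$ contains no constant morphism of infinite order.

\begin{theorem}\label{const} Let $\Gamma$ be a finitely generated group of morphisms $C\to A$, and let $\VV\subset C\times A$ be Zariski closed. Assume that either

\medskip $(1)$ $\Gamma$ is constant-free; or

\medskip $(2)$ $\Gamma$ is cyclic and $\VV=C\times V$ for some $V\subset A$.

\medskip \noindent Then the points $t\in C(\qb)$ such that $(t,\gamma(t))\in\VV$ for some $\gamma\in\Gamma$ whose graph is not contained in $\VV$ form a set of bounded height.
\end{theorem}

The next statement contains the example proposed in \cite{AMZ17}.

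\begin{corollary}\label{mult} $(1)$ Let $C\subset A$ be an irreducible curve and $V\subset A$ a closed subvariety. The points $P\in C(\qb)$ with $nP\in V$ for some $n\in\ZZ$ such that $nC\not\subset V$ form a set of bounded height.

\medskip $(2)$ Let $E$ be the elliptic curve $y^2=x^3+x+1$, let $c\in\qb$, and let $C,C'\subset E^2$ be the curves $x_1+x_2=1$ and $x_1+x_2=c$. The points $P\in C(\qb)$ with $nP\in C'$ for some $n>1$ form a set of bounded height.
\end{corollary}

\begin{remark} $(1)$ As noted in \cite[Section 2.3]{AMZ17}, the case $C'=C$ is covered by R\'emond's form of Vojta's inequality. Ge \cite{Ge24} proved a bounded height theorem for abelian schemes over a base of any dimension. It concerns intersections with group subschemes, whereas $X_t$ and $\VV$ have no group structure. Our proof of Theorem \ref{const} combines a zero estimate by Wronskians, as in \cite{AMZ17}, with Bombieri's representation of sections by tuples of polynomials \cite{Bo90}.

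\medskip $(2)$ The pencil in Theorem \ref{hyp} is not isotrivial, and the proof uses its point $P$ in an essential way. We do not settle the analogue of Theorem \ref{const} for arbitrary non-isotrivial abelian schemes.
\end{remark}

Section \ref{prel} collects standard facts and computes some heights in the pencil. Section \ref{tel} contains the technical lemmas from which Theorem \ref{hyp} and Corollary \ref{cf} are deduced in Section \ref{pf1}. Theorem \ref{const} and Corollary \ref{mult} are proved in Section \ref{pf2}, independently of Sections \ref{tel} and \ref{pf1}.

\section{Preliminaries}\label{prel}

Absolute values on a number field extend the usual ones on $\QQ$. Sums $\sum_v$ over places carry the usual weights, so that $h(a)=\sum_v\log\max(1,|a|_v)$. We write $\CC_v$ for the completed algebraic closure at $v$. We put $\epsilon_v=1$ if $v$ is archimedean or divides $2$, and $\epsilon_v=0$ otherwise.

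We recall four standard facts.

\medskip \noindent\textbf{(F1)} If $Y\subset\PP^a\times\PP^b$ is constructible with finite fibres over $\PP^a$, then $h(q)\ll h(p)+1$ for $(p,q)\in Y(\qb)$. This follows by Noetherian induction, since on each stratum the coordinates of $q$ are algebraic over those of $p$.

\medskip \noindent\textbf{(F2)} (Absolute Siegel lemma, \cite[Theorem 2.2]{RT96}.) A subspace of $\qb^N$ of dimension $\ell\geq1$, defined by $M$ linear forms of height at most $H$, contains a non-zero vector of height at most $M(H+\log N)/\ell+\ell$.

\medskip \noindent\textbf{(F3)} (Eisenstein's theorem, \cite[Theorem 11.4.1]{BG06}.) Let $x,g$ be rational functions on a curve, with $x$ non-constant, and let $\delta_i=(d/dx)^i/i!$. For all points $t$ outside a finite set and all $\kappa\geq0$, the affine height of $(\delta_0g(t),\dots,\delta_\kappa g(t))$ is $\ll(\kappa+1)(h(x(t))+1)$.

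\medskip \noindent\textbf{(F4)} (Implicit function theorem.) There is an absolute integer $c$ with the following property. Let $M\geq 2^{\epsilon_v}$, and let $G\in\CC_v[u,w]$ have degree at most $8$ and coefficients bounded by $M$. Suppose that $G(u_0,w_0)=0$, that $|u_0|,|w_0|\leq M$, and that $|G_w(u_0,w_0)|\geq1/M$. Then $G=0$ defines an analytic function $w(u)$ on $|u-u_0|<M^{-c}$ with $w(u_0)=w_0$ and $|w(u)-w_0|\leq1$.

\medskip We turn to the pencil. Let $\iota$ be the hyperelliptic involution, $K=\infty_++\infty_-$, and
\[ \eta=h(t)/6. \]
If $t=s^6$, then in the coordinates $\xi=s/x$, $Y=y/x^3$ the curve becomes
\begin{equation}\label{inf} Y^2=1+s^{-5}\xi^5+\xi^6, \end{equation}
which is smooth at $s=\infty$. The five roots $\alpha$ of $f'=6x^5+1$ give the five distinct non-zero singular values $t=-5\alpha/6$. Each singular fibre is irreducible with one node.

The function $y-x^3$ has divisor $Q+2\infty_+-3\infty_-$, where $Q=(-t,-t^3)$. Hence $3\sigma=[\infty_+-Q]$. In general,
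\begin{equation}\label{nk} n\sigma=[\infty_+-R]\ \Longrightarrow\ (1-n)\sigma=[\infty_+-\iota R] \ \text{ and }\ [2R-K]=(1-2n)\sigma. \end{equation}
In particular, $P=\iota Q=(-t,t^3)$ satisfies $[2P-K]=5\sigma$.

\begin{lemma}\label{ident} If $n\notin\{-2,0,1,3\}$, then $n\sigma(t)\in X_t$ for only finitely many $t$.
\end{lemma}

\begin{proof} Otherwise $n\sigma=[\infty_+-R]$ for a section $R$ of the pencil. We work over $\CC$ with the model (\ref{inf}) near $s=\infty$, and put $\varepsilon=s^{-5}$. Since $\xi(Q)=-\varepsilon$, we have $3\sigma=0$ at $\varepsilon=0$. If $n\equiv2 \pmod 3$, then $R+\infty_-\sim2\infty_+$ on that fibre, which is impossible because $h^0(2\infty_+)=1$.

By (\ref{nk}) we may therefore assume that $n=3l$. Then $R\to\infty_+$ as $\varepsilon\to0$. Abel's theorem gives $\int_{\infty_+}^R\omega=l\int_{\infty_+}^Q\omega$ along short paths, for $\omega=d\xi/Y$ and $\omega=\xi\, d\xi/Y$. Thus $\xi(R)=-l\varepsilon+o(\varepsilon)$ and $\xi(R)^2=l\varepsilon^2+o(\varepsilon^2)$. So $l^2=l$ and $n\in\{0,3\}$.
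\end{proof}

Let $\hh$ be the canonical height on the Jacobian of $X_t$ attached to twice the theta divisor. For affine points $S_1,S_2$ with $x_1\neq x_2$, the image of $[S_1+S_2-K]$ under the Kummer map is $\kappa(S_1,S_2)=(\kappa_1:\kappa_2:\kappa_3:\kappa_4)$, where
\[ \kappa_1=1,\quad \kappa_2=x_1+x_2,\quad \kappa_3=x_1x_2,\quad \kappa_4=\frac{2t+x_1+x_2+2x_1^3x_2^3-2y_1y_2}{(x_1-x_2)^2} \]
(\cite[Chapter 3]{CF96}). The numerator of $\kappa_4$ equals $(y_1-y_2)^2-(x_1^3-x_2^3)^2$. So on the affine part of $X_t\times X_t$, the only pole of $\kappa_4$ is a double pole along the antidiagonal $\Delta^-=\{(S,\iota S)\}$.

\begin{lemma}\label{hts} As $\eta\to\infty$, we have $\hh(\sigma(t))=(2+o(1))\eta$. Moreover, uniformly in the points,
\[ h(\kappa(S_1,S_2))=\hh([S_1+S_2-K])+O(\eta),\qquad h(x(S))=\tfrac18\hh([2S-K])+O(\eta). \]
\end{lemma}

\begin{proof} Over the $s$-line, the pencil has a regular model with irreducible fibres, on which the sections $\infty_\pm$ are disjoint. The differential $d(1/x)$ generates their conormal bundles for $s\neq\infty$. It has a simple zero at $s=\infty$, because $1/x=\xi/s$. So both sections have self-intersection $-1$. By the Faltings--Hriljac formula \cite{Hr85}, the canonical height of $\sigma$ over $\qb(s)$ is $-(\infty_+-\infty_-)^2=2$. Since $h(s)=\eta$, the first claim follows from \cite[Theorem B]{Si83}.

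By \cite[Theorem A]{Si83}, $\hh$ differs from the height of the Kummer image by $O(\eta)$. This gives the second claim. The Kummer image of $[2S-K]$ is $(4f:8xf:4x^2f:1-24x^5-36tx^4)$. This is a morphism $\PP^1\to\PP^3$ of degree $8$ over $\QQ(t)$, and the third claim follows.
\end{proof}

\section{Technical lemmas}\label{tel}

In this section and the next, $k$ is an integer larger than an absolute constant, and $\eta\geq1$. The integer $D$ is a multiple of $56k$ which is sufficiently large in terms of $k$. Constants in $O(\cdot)$ are absolute, and $c$ denotes an absolute constant which may change from line to line. Put
\begin{equation}\label{par} d_1=\frac{kD}{8},\qquad \rho=\frac{60D}{7k},\qquad d_2=\frac{D+\rho}{2}. \end{equation}

A \textit{monomial} is a function $x^iy^a$ with $a\in\{0,1\}$, and its \textit{weight} is $i+3a$. Let $U(d_1,d_2)$ be the space with basis the products $\mu(x_1,y_1)\mu'(x_2,y_2)$, where $\mu$ and $\mu'$ are monomials with the same $a$ and with weights at most $d_1$ and $d_2$. The weight of such a product is the sum of the two weights. Elements of $U=U(d_1,d_2)$ are invariant under $(\iota,\iota)$. We regard them as sections of $d_1K_1+d_2K_2$, where $K_i$ is the pull-back of $K$ from the $i$-th factor of $X_t\times X_t$. Let
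\[ \EE_t=\{\Phi\in U:\Phi\text{ vanishes to order at least }D\text{ along }\Delta^-\}. \]

At a point of $X_t\times X_t$ with local parameters $z_1,z_2$ on the two factors, we order the terms $z_1^iz_2^j$ by the value of $28i+k^2j$, and then by $j$. The \textit{leading exponent} of a non-zero power series is the least $(i,j)$ that occurs in it. Its \textit{index} is the corresponding value of $28i+k^2j$. Neither changes if we change the local parameters or multiply by a unit.

The first lemma is a case of Vojta's version of Dyson's lemma \cite{Vo89}. We include the proof.

\begin{lemma}\label{dys} Let $S_1,S_2\in X_t$ be affine points, not fixed by $\iota$, with $x(S_1)\neq x(S_2)$. Then every non-zero $\Phi\in\EE_t$ has index at most $(2k+1)D$ at $(S_1,S_2)$. Consequently, the set $\mathcal{A}$ of leading exponents of elements of $\EE_t$ satisfies
\[ \dim\EE_t=\#\mathcal{A}\leq\Big(\frac1{14}+O\Big(\frac1k\Big)\Big)D^2,\qquad \sum_{(i,j)\in\mathcal{A}}(28i+k^2j)\leq\Big(\frac2{21}+O\Big(\frac1k\Big)\Big)kD^3. \]
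\end{lemma}

\begin{proof} Let $L=\sum e_iZ_i$ be the divisor of the section $\Phi$ minus $D\Delta^-$, with the $Z_i$ distinct irreducible curves. Put $F_1=\{\mathrm{pt}\}\times X_t$ and $F_2=X_t\times\{\mathrm{pt}\}$. Then
\[ L\cdot F_1=\rho,\qquad L\cdot F_2=2d_1-D,\qquad L^2=4d_1\rho-4d_2D-2D^2\leq\tfrac27D^2. \]
By symmetry, $\Phi$ has the same index $\nu$ at $(S_1,S_2)$ and at $(\iota S_1,\iota S_2)$. Let $\nu_i$ be the sum of the indices of local equations of $Z_i$ at these two points. Then $\sum e_i\nu_i=2\nu$. Put $\nu^*=\min(\nu,3kD)$. We claim that
\begin{equation}\label{comp} Z_i\cdot L+2\rho\,(Z_i\cdot F_1)\geq\frac{\nu_i(\nu^*-28\rho)}{28k^2}. \end{equation}

A fibre contains at most one of the two points. If $Z_i$ is of type $F_1$, then $\nu_i\leq28$ and $Z_i\cdot L=\rho\geq3D/k$. If $Z_i$ is of type $F_2$, then $\nu_i\leq k^2$ and $Z_i\cdot L\geq3kD/28$. So (\ref{comp}) holds for fibres.

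Suppose that $Z_i$ is not a fibre. Then $e_i\leq L\cdot F_1=\rho$. Differentiate a local equation of $L$ exactly $e_i$ times in the first variable, and restrict to $Z_i$. This gives a non-zero section of $(L+e_iK_1)|_{Z_i}$. At our two points, the derivative has index at least $\nu-28\rho$. Two germs with indices $a$ and $b$ have intersection multiplicity at least $ab/(28k^2)$, as one sees by substituting $z_1=u_1^{28}$ and $z_2=u_2^{k^2}$. Since $K_1\equiv2F_1$, we obtain (\ref{comp}).

Multiply (\ref{comp}) by $e_i$ and sum over $i$. If $\nu^*>28\rho$, we get
\[ 2\nu^*(\nu^*-28\rho)\leq28k^2(L^2+2\rho^2)\leq8k^2D^2+O(D^2). \]
In all cases $\nu^*\leq2kD+O(D/k)$, and hence $\nu=\nu^*\leq(2k+1)D$. Thus $\mathcal{A}$ lies in a triangle of area $(2k+1)^2D^2/(56k^2)$, on which $28i+k^2j$ has mean value $\frac23(2k+1)D$. This gives the last two estimates.
\end{proof}

Put $\lambda_v=\max(1,|t|_v^{1/6})$, so that $\sum_v\log\lambda_v=\eta$. For $\Phi\in U$, let $\|\Phi\|_v$ be the maximum of $|a|_v\lambda_v^w$, where $a$ runs over the coefficients of $\Phi$ and $w$ is the weight of the corresponding basis element. Let $E\subset U$ be a subspace with Pl\"ucker coordinates $p_I$, and let $w(I)$ be the total weight of the basis elements in $I$. We set
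\begin{equation}\label{hE} h(E)=\sum_v\log\max_I\big(|p_I|_v\lambda_v^{w(I)}\big). \end{equation}

\begin{lemma}\label{sub} There is a subspace $E\subset\EE_t$ with
\[ \dim E=\Big(\frac1{14}+O\Big(\frac1k\Big)\Big)D^2,\qquad h(E)\leq\Big(\frac{17}{672}+O\Big(\frac1k+\frac1\eta\Big)\Big)kD^3\eta. \]
\end{lemma}

\begin{proof} We first work with the generic curve $y^2=x^6+x+\tau$ over $F=\qb(\tau)$. Let $\EE\subset U$ be the corresponding $F$-space. For $p\in\PP^1(\qb)$ put $|a|_p=\exp(-\ord_pa)$. Put $\lambda_\infty=\exp(1/6)$, and $\lambda_p=1$ for $p\neq\infty$. As above, this defines norms on $U$ and on the polynomial functions of $(x,y)$. We call them the \textit{standard} norms.

For an $F$-space $W$ with an ultrametric norm at each $p$ and a basis $w_1,\dots,w_r$, put $h_F(W)=\sum_p\log\|w_1\wedge\dots\wedge w_r\|_p$. This height is additive in exact sequences, for the induced and quotient norms. It increases when the norms increase.

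\medskip \noindent\textit{Step 1: the filtration.} Let $U_j\subset U$ consist of the elements vanishing to order at least $j$ along $\Delta^-$, so that $U_D=\EE$. Let $\partial=y\,d/dx$, acting on the second factor. For $\Phi\in U_j$ put
\[ c_j(\Phi)=(\partial^j\Phi)|_{\Delta^-}, \]
regarded as a function of $(x_1,y_1)$. The kernel of $c_j$ is $U_{j+1}$.

Put $m=d_1+d_2$. The differential $c_j(\Phi)(dx/y)^j$ has poles bounded by $mK$, and $dx/y$ has divisor $K$. Moreover $\iota^*c_j(\Phi)=(-1)^jc_j(\Phi)$. So $c_j$ takes values in the space $T_j$ spanned by the monomials $x^iy^a$ of weight at most $m+j$ with $a\equiv j \pmod 2$. We have
\[ \dim U-\sum_{j<D}\dim T_j=d_1\rho-d_2D-\tfrac12D^2+O(kD)=\Big(\frac1{14}+O\Big(\frac1k\Big)\Big)D^2. \]
This is a lower bound for $\dim\EE$. Lemma \ref{dys}, whose proof is valid over $\overline F$, gives a matching upper bound. Therefore
\begin{equation}\label{cok} \dim\EE=\Big(\frac1{14}+O\Big(\frac1k\Big)\Big)D^2,\qquad\sum_{j<D}\dim\operatorname{coker}c_j=O(D^2/k). \end{equation}

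The derivation $\partial$ has operator norm at most $\lambda_p^2$. We give $T_j$ the standard norm multiplied by $\lambda_p^{-2j}$. Then $c_j$ has norm at most $1$ at every $p$.

\medskip \noindent\textit{Step 2: the singular fibres.} We now change the norms at each of the five singular values $p$. Let $(\alpha,0)$ be the node and $q=\tau-p$. Write $f=q+u^2$, where $u=u(x)$ is a formal parameter at $\alpha$. Put $z=y+u$ and $w=y-u$. The completed local ring of the total space at the node is $\qb[[z,w]]$, and
\[ q=zw,\qquad\iota(z,w)=(-w,-z),\qquad\partial=u'(x)\,\delta,\quad\text{where }\delta=z\partial_z-w\partial_w. \]
For $0<\theta<1/2$, let $v_\theta$ be the monomial valuation with $v_\theta(z)=\theta$ and $v_\theta(w)=1-\theta$. It extends $\ord_p$. For $\Lambda>0$ and a polynomial function $g$ of $(x,y)$ over $F$, define
\[ \log\|g\|_\Lambda=\sup_{0<\theta<1/2}\big(\Lambda\theta(1-\theta)-v_\theta(g)\big). \]
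The initial form of $q^b(x-\alpha)^iy^a$ is a constant times $z^{b+i+a}w^b$. So for fixed $a$, the functions $(x-\alpha)^iy^a$ are orthogonal for $\|\cdot\|_\Lambda$, and
\[ \log\|(x-\alpha)^iy^a\|_\Lambda=\frac{\max(\Lambda-i-a,0)^2}{4\Lambda}. \]
These functions are orthonormal for the standard norm. Hence $\|\cdot\|_\Lambda$ dominates the standard norm. On the span of the $x^iy^a$ of weight at most $d$, where $d\geq\Lambda+3$, it raises the logarithm of the norm of the determinant by $\Lambda^2/12+O(\Lambda+1)$.

We take $\Lambda=D^2/(2\rho)=7kD/120$. Write $\Phi=\sum_\mu g_\mu(x_1,y_1)\mu(x_2,y_2)$, where $\mu$ runs over the $D+\rho-1$ monomials of weight at most $d_2$. At $p$, give $U$ the norm $\max_\mu\|g_\mu\|_\Lambda$ and give $T_j$ the norm $\|\cdot\|_{\Lambda+j}$. We claim that $c_j$ still has norm at most $1$.

Let $\Phi\in U_j$, and let $\Pi\in\QQ[Z]$ be any monic polynomial of degree $j$. The derivatives of $\Phi$ of order less than $j$ vanish on $\Delta^-$, so
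\[ c_j(\Phi)=u'(x)^j\sum_\mu g_\mu\cdot\iota^*\big(\Pi(\delta)\mu\big). \]
The term $z^az'^{\,b}$ with $z'=w$ is an eigenvector of $\delta$ with eigenvalue $l=a-b$. Its pull-back by $\iota$ has valuation at least
\[ \ell(l)=(1-\theta)\max(l,0)+\theta\max(-l,0). \]
For $r\geq0$, at most $1+r/(\theta(1-\theta))$ integers $l$ satisfy $\ell(l)\leq r$. Choose as the roots of $\Pi$ the $j$ integers with the smallest values of $\ell$. Every other integer $l$ has $\ell(l)\geq j\theta(1-\theta)$. Thus
\[ v_\theta(c_j(\Phi))\geq\min_\mu v_\theta(g_\mu)+j\theta(1-\theta), \]
which proves the claim.

\medskip \noindent\textit{Step 3: the height of $\EE$.} We use the new norms. Since $c_j$ does not increase norms,
\[ h_F(U_j/U_{j+1})\geq h_F(\operatorname{im}c_j)=h_F(T_j)-h_F(\operatorname{coker}c_j). \]
The cokernel has a basis formed by images of monomials, so its height is at most $O(kD)$ times its dimension. By (\ref{cok}),
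\[ h_F(\EE)\leq h_F(U)-\sum_{j<D}h_F(T_j)+O(D^3). \]
Adding the weights at $\infty$ and the contributions of the five singular values, we find
\begin{align*}
6h_F(U)&=d_1d_2m+\tfrac52(D+\rho)\Lambda^2+O(D^3),\\
6\sum_{j<D}h_F(T_j)&=\sum_{j<D}\Big(\tfrac12(m+j)^2-2j(m+j)+\tfrac52(\Lambda+j)^2\Big)+O(D^3)\\
&=\tfrac12m^2D-\tfrac12mD^2+\tfrac52(D\Lambda^2+D^2\Lambda)+O(D^3).
\end{align*}
Using (\ref{par}), we obtain
\begin{equation}\label{geo}
\begin{aligned}
6h_F(\EE)&\leq\tfrac12m(d_1\rho-d_2D+D^2)-\tfrac52(D^2\Lambda-\rho\Lambda^2)+O(D^3)\\
&=\Big(\frac{11}{112}-\frac7{96}\Big)kD^3+O(D^3)=\frac{17}{672}kD^3+O(D^3).
\end{aligned}
\end{equation}
The standard norms on $U$ are no larger than the new ones, so (\ref{geo}) holds for them as well.

\medskip \noindent\textit{Step 4: specialization.} Near the generic point of $\Delta^-$, put $x_1=x$ and $x_2=x+4f(x)Z$. Then
\[ y_1y_2=-f(x)(1+4Zg)^{1/2},\qquad g=\frac{f(x+4f(x)Z)-f(x)}{4f(x)Z}\in\ZZ[\tau,x,Z]. \]
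The space $\EE$ is defined by the vanishing of the coefficients of $x^iZ^j$ in $\Phi$ for $j<D$. The same equations with $\tau=t$ define $\EE_t$. Since $d_2\leq D$, their coefficients are polynomials in $\ZZ[\tau]$ of degree $O(D)$ whose coefficients are bounded by $\exp(O(D))$.

There are $O(kD^2)$ unknowns. Take the maximal minors of a maximal independent set of equations and remove their common factor. This gives coprime Pl\"ucker coordinates $p_I\in\ZZ[\tau]$ of $\EE$. By Gelfond's inequality (\cite[Lemma 1.6.11]{BG06}), their degrees and the logarithms of their coefficients are $O(kD^3)$. For the standard norms,
\[ 6h_F(\EE)=\max_I\,(6\deg p_I+w(I)). \]
The numbers $p_I(t)$ do not all vanish. They are the Pl\"ucker coordinates of a subspace $E\subset\EE_t$ of dimension $\dim\EE$. Since $|t|_v\leq\lambda_v^6$, formula (\ref{hE}) gives $h(E)\leq6h_F(\EE)\eta+O(kD^3)$. The lemma follows from (\ref{cok}) and (\ref{geo}).
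\end{proof}

The last lemma controls the cost of differentiation. Let $\operatorname{disc}(t)$ be the discriminant of $f$, and put
\[ m_v=2^{\epsilon_v}\max\big(1,|t|_v,|t\operatorname{disc}(t)|_v^{-1}\big). \]
Then $\sum_v\log m_v=O(\eta)$. For $P=(-t,t^3)$ and another affine point $R$, put
\[ b_P=2^{c\epsilon_v}\lambda_v^5,\qquad r_P=2^{c\epsilon_v}\lambda_v^7,\qquad b_R=r_R=m_v^c\max(1,|x(R)|_v). \]

\begin{lemma}\label{disc} Let $S\in\{P,R\}$ and let $v$ be a place. There are an analytic map $\phi_S$ from the disc $|z|<1$ to $X_t(\CC_v)$ and an analytic function $g_S$ on the disc, with $\phi_S(0)=S$ and $g_S(0)=1$, such that the following hold.

\medskip $(1)$ For each monomial $\mu$ of weight $w\leq d$, the function $g_S^d\cdot(\mu\circ\phi_S)$ is analytic and bounded by $\lambda_v^wb_S^d$.

\medskip $(2)$ At $z=0$ we have $\phi_S^*(dx/y)=\delta_S\,dz$ with $|\delta_S|_v\geq1/r_S$.
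\end{lemma}

\begin{proof} In each case we apply (F4) and rescale the parameter.

Let $S=P$ and $|t|_v\leq1$. In terms of $u=y+x^3$, the curve is $x+t-u^2+2ux^3=0$. At $P$ we have $u=0$, the partial derivative in $x$ is $1$, and $dx/y=2\,du$. We use the parameter $u$ and take $g_P=1$.

Let $S=P$ and $|t|_v>1$. In the model (\ref{inf}), $P$ is the point $(\xi,Y)=(-s^{-5},-1)$, and $|s|_v=\lambda_v$. We use the parameter $\xi-\xi(P)$ and take $g_P=x(P)/x$. Then
\[ g_P^d\,x^iy^a=x(P)^d(\xi/s)^{d-w}Y^a,\qquad dx/y=-\xi\,d\xi/(s^2Y), \]
and both claims follow.

Let $S=R$ and $|x(R)|_v\leq1$. The discriminant lies in the ideal $(f,f')$ of $\ZZ[t,x]$. So one of $|2y|_v$ and $|f'(x)|_v$ is at least $m_v^{-c}$ at $R$, and both are at most $m_v^c$. Accordingly we use $x$ or $y$ as the parameter. We take $g_R=1$ and note that $dx/y=2\,dy/f'(x)$.

Finally, let $|x(R)|_v>1$. We argue in the same way on $Y^2=1+u^5+tu^6$, where now $u=1/x$. The resultant of the right-hand side and its derivative is $\pm t\operatorname{disc}(t)$. We take $g_R=x(R)/x$ and use $dx/y=-u\,du/Y$.
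\end{proof}

\section{Proof of Theorem \ref{hyp}}\label{pf1}

\begin{proof}[Proof of Theorem \ref{hyp}] Suppose that $n\sigma(t)\in X_t$, and put $k=|2n-1|$. By Lemma \ref{ident}, bounded values of $k$ contribute only finitely many $t$. It therefore suffices to reach a contradiction when both $k$ and $\eta$ are sufficiently large. We write $o(1)$ for a quantity that tends to $0$ as $\min(k,\eta)\to\infty$.

By (\ref{nk}), there is $R\in X_t$ with $[2R-K]=k\sigma$. Put $h_0=\hh(\sigma(t))=(2+o(1))\eta$. Since $\sigma(t)$ has infinite order, $R$ is an affine point, $R\neq\iota R$, and $x(R)\neq x(P)$. We have $2[P+R-K]=(k+5)\sigma$, so Lemma \ref{hts} gives
\begin{equation}\label{hR} h(x(R))=\frac{k^2}8h_0+O(\eta),\qquad h(\kappa(P,R))=\frac{(k+5)^2}4h_0+O(\eta). \end{equation}

Let $E$ be as in Lemma \ref{sub}, and put $e=\dim E$. Choose local parameters $z_1$ at $P$ and $z_2$ at $R$ whose differentials agree with $dx/y$ at these points. Choose a basis $\Phi_1,\dots,\Phi_e$ of $E$ with distinct leading exponents $(i_1,j_1),\dots,(i_e,j_e)$ at $(P,R)$. Let $\beta\in\qb^\times$ be the product of the leading coefficients. We shall estimate $\beta$ at every place.

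Put $d_1'=d_1+D/2$ and $d_2'=d_2+D/2$. We claim that for $\Phi\in E\otimes\CC_v$ and $1\leq l\leq4$,
\begin{equation}\label{poly} \Phi\kappa_l^{D/2}\in U(d_1',d_2')\otimes\CC_v,\qquad\|\Phi\kappa_l^{D/2}\|_v\leq2^{c\epsilon_vkD}\lambda_v^{2D}\|\Phi\|_v. \end{equation}
This is clear for $l\leq3$. For $l=4$, the product is regular on the affine part of $X_t\times X_t$, because $\Phi$ vanishes to order $D$ along $\Delta^-$. Multiplying $\Phi$ by the $(D/2)$-th power of the numerator of $\kappa_4$ raises both degrees by $3D/2$. It multiplies the norm by at most $2^{c\epsilon_vkD}\lambda_v^{3D}$. The exact division by $(x_1-x_2)^D$ lowers both degrees by $D$. It multiplies the norm by at most $2^{c\epsilon_vkD}\lambda_v^{-D}$, as one sees by expanding $x_1^{-D}(1-x_2/x_1)^{-D}$. This proves (\ref{poly}).

Fix $v$, and choose $l$ with $|\kappa_l(P,R)|_v$ maximal. Let $\ell_a(\Phi)$ be the Taylor coefficient with exponent $(i_a,j_a)$ of
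\[ g_P^{d_1'}\,g_R^{d_2'}\cdot(\Phi\kappa_l^{D/2})\circ(\phi_P,\phi_R). \]
By Lemma \ref{disc}, (\ref{poly}) and Cauchy's inequality,
\[ |\ell_a(\Phi)|_v\leq N_v\|\Phi\|_v,\qquad N_v=2^{c\epsilon_vkD}\lambda_v^{2D}\,b_P^{d_1'}b_R^{d_2'}. \]
With the exponents in increasing order, the matrix $(\ell_a(\Phi_b))$ is triangular. Its determinant is
\[ \beta\cdot\kappa_l(P,R)^{De/2}\prod_a\delta_P^{i_a}\delta_R^{j_a}. \]
This determinant depends only on $\Phi_1\wedge\dots\wedge\Phi_e$. Let $p_I$ be the coordinates of this wedge product. Apply Cramer's rule to a minor for which $|p_I|_v\lambda_v^{w(I)}$ is largest. This gives a basis of $E\otimes\CC_v$ with the same wedge product, for which the product of the norms is at most $\max_I|p_I|_v\lambda_v^{w(I)}$. Hence
\[ |\beta|_v\,\max_l|\kappa_l(P,R)|_v^{De/2}\leq(e!)^{\epsilon_v}N_v^e\,\max_I\big(|p_I|_v\lambda_v^{w(I)}\big)\prod_ar_P^{i_a}r_R^{j_a}. \]

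We take logarithms and sum over $v$. The product formula yields
\begin{equation}\label{main} 0\leq h(E)+eS_1+S_2+O(e\log e), \end{equation}
where
\begin{align*}
S_1&=5d_1'\eta+d_2'\,h(x(R))-\tfrac12D\,h(\kappa(P,R))+O(D\eta+kD),\\
S_2&=\sum_a\Big(i_a\big(7\eta+O(1)\big)+j_a\big(h(x(R))+O(\eta)\big)\Big).
\end{align*}
We have $d_2'=D+30D/(7k)$. So when we substitute (\ref{hR}) into $S_1$, the terms in $k^2Dh_0$ cancel, and
\[ S_1=kD\Big(\frac58\eta+\frac{15}{28}h_0-\frac54h_0\Big)+O(D\eta+kD)=\Big(-\frac{45}{56}+o(1)\Big)kD\eta. \]
By (\ref{hR}) and Lemma \ref{dys},
\[ S_2\leq\Big(\frac14+o(1)\Big)\eta\sum_a(28i_a+k^2j_a)\leq\Big(\frac1{42}+o(1)\Big)kD^3\eta. \]
Divide (\ref{main}) by $kD^3\eta$ and use Lemma \ref{sub}. We obtain
\[ 0\leq\frac{17}{672}-\frac1{14}\cdot\frac{45}{56}+\frac1{42}+o(1)=-\frac{13}{1568}+o(1). \]
This is the required contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cf}] We have $\deg a_0=3$ and $\deg a_1=2$. Let $p/q=[a_0,\dots,a_{i-1}]$ be a convergent with $i\geq2$, and put $n=\deg p\geq5$. The polynomial $p^2-fq^2$ has degree $3-\deg a_i$. Suppose that this degree is $b\leq1$. Then $p-qy$ has divisor $(n-b)\infty_+-n\infty_-+Z$, where $Z$ is effective of degree $b$. Hence $n\sigma(t)\in X_t$, and Theorem \ref{hyp} applies. The last assertion follows from Northcott's theorem.
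\end{proof}

\section{Proofs of remaining theorems}\label{pf2}

Embed $A$ in $\PP^m$, with coordinates $X_0,\dots,X_m$, by a symmetric very ample line bundle $L$. Let $\hh$ now denote the canonical height attached to $L$. The height $h(W)$ of a subvariety $W\subset A$ is that of its Chow point.

Fix $t_0\in C$ and a non-constant function $x$ whose only pole is $t_0$, of order $e$. Put $h(t)=h(x(t))/e$. Choose $f_1,\dots,f_e$ in the ring $\OO(C\setminus\{t_0\})$ such that, for every $d$, the products $x^if_l$ with a pole of order at most $d$ form a basis of $H^0(C,\OO(dt_0))$.

For $\gamma:C\to A$, put $n(\gamma)=\deg\gamma^*L$. The morphisms $\varphi$ with $\varphi(t_0)=0$ form a lattice $M$, on which $n$ is a positive definite quadratic form. Apply N\'eron's estimate (\cite[Theorem B.5.9]{HS00}) to the elements of a basis of $M$ and to their pairwise sums. By bilinearity, we get
\begin{equation}\label{ner} \hh(\varphi(t))=n(\varphi)\Big(h(t)+O\big(1+\sqrt{h(t)}\big)\Big) \end{equation}
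uniformly for $\varphi\in M$ and $t\neq t_0$.

\begin{proposition}\label{key} For each $b\geq1$ there are a constant $c$ and a finite set $\mathcal{B}$ of non-zero abelian subvarieties of $A$ with the following property. Let $W\subset A$ be an irreducible subvariety of degree at most $b$. Let $\varphi\in M$ with $n=n(\varphi)\geq c$, and let $t\in C(\qb)$ with $y=\varphi(t)\in W$. Then either $y+B\subset W$ for some $B\in\mathcal{B}$, or
\[ h(t)\leq c\big(1+h(W)/n\big). \]
\end{proposition}

\begin{proof} Implied constants depend only on $b$ and the data fixed above. We may assume that $n$ and $h(t)$ are large. We argue by induction on $\dim W$, for all $b$ at once. If $W$ is a point, the bound follows from (\ref{ner}).

The stabilizer $\bigcap_{w\in W}(W-w)$ of $W$ has bounded degree, and $A$ has only finitely many abelian subvarieties of bounded degree. So if the stabilizer is infinite, the first alternative holds. We assume from now on that it is finite, and put $H=n+h(W)$.

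\medskip \noindent\textit{Step 1: a line bundle with many sections.} Subvarieties of degree at most $b$ form a bounded family. So we can fix $D\ll1$ such that each of them, say $W'$, is cut out by forms of degree $D$, has $H^i(W',L^D)=0$ for $i>0$, and has $H^0(W',L^D)$ and $H^0(W',L^{2D})$ spanned by restrictions of forms.

The spaces $H^0(W-a,L^D)$, for $a\in A$, are the fibres of a vector bundle $\mathcal{Q}$ on $A$ of bounded rank. It is a quotient of the trivial bundle of forms of degree $D$. The fibres of the resulting morphism from $A$ to a Grassmannian are the cosets of the stabilizer of $W$. Hence $\det\mathcal{Q}$ is ample. As $W$ varies in a bounded family, only finitely many numerical classes $\det\mathcal{Q}$ occur. It follows that $\deg\varphi^*\mathcal{Q}\gg n$.

Define $\psi_\pm:C\times W\to A$ by $\psi_\pm(T,w)=w\pm\varphi(T)$. Since $L$ is symmetric,
\[ \psi_+^*L\otimes\psi_-^*L\cong\varphi^*L^2\boxtimes L^2. \]
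Put $d=2Dn-\lceil\varepsilon n\rceil$ with a small $\varepsilon>0$, and
\[ \mathcal{M}=\big(\OO(dt_0)\boxtimes L^{2D}\big)\otimes\psi_+^*L^{-D}. \]
The direct image of $\psi_-^*L^D$ on $C$ is $\varphi^*\mathcal{Q}$. So the direct image of $\mathcal{M}$ is $\varphi^*\mathcal{Q}$ twisted by a line bundle of degree $-\lceil\varepsilon n\rceil$. By Riemann--Roch, we can fix $\varepsilon$, depending only on $b$, such that $h^0(\mathcal{M})\gg n$.

\medskip \noindent\textit{Step 2: a tuple of small height.} Choose a basis of $H^0(W,L^{2D})$ consisting of monomials $\mu$ in $X_0,\dots,X_m$. Let $\mathcal{S}$ be the space of tuples $(G_0,\dots,G_m)$ of elements of $H^0(C,\OO(dt_0))\otimes H^0(W,L^{2D})$ satisfying
\begin{equation}\label{rel} G_i\cdot\psi_+^*X_j^D=G_j\cdot\psi_+^*X_i^D\qquad(0\leq i,j\leq m). \end{equation}
A section $s$ of $\mathcal{M}$ gives the tuple $(s\cdot\psi_+^*X_j^D)_j$. Hence $\dim\mathcal{S}\gg n$.

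We use the $O(n)$ coefficients of the $G_j$ in the basis $x^if_l\otimes\mu$ as coordinates. The two sides of (\ref{rel}) have degree $d+Dn$ on each curve $C\times\{w\}$. It therefore suffices to impose (\ref{rel}) on $\{T\}\times W$ for $d+Dn+1$ points $T$. We choose these points so that $x(T)$ is a root of unity. Then $\hh(\varphi(T))\ll n$ by (\ref{ner}).

For each such $T$, the condition on $(G_j(T,\cdot))_j$ defines a subspace of a space of bounded dimension. This subspace depends constructibly on $W$ and $\varphi(T)$. By (F1), it is defined by $O(1)$ linear forms of height $O(H)$. Thus $\mathcal{S}$ is defined by $O(n)$ linear forms of height $O(H)$. By (F2), it contains a non-zero tuple $(G_j)$ of height $O(H)$.

\medskip \noindent\textit{Step 3: descent.} Suppose that the functions $G_j(\cdot,y)$ on $C$ are all zero. Some $x^if_l$ has a non-zero coefficient in some $G_j$. This coefficient is a form $G$ of degree $2D$ and height $O(H)$, which vanishes at $y$ but not on $W$. Let $W'$ be a component of $W\cap\{G=0\}$ containing $y$. It has bounded degree, and $h(W')\ll H$ by (F1). The induction hypothesis for $W'$ gives the assertion.

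\medskip \noindent\textit{Step 4: the zero estimate.} Suppose now that the functions $G_j(\cdot,y)$ are not all zero, and let $\kappa$ be the least of their orders at $t$. Write $G_j=\sum_\mu g_{j\mu}\otimes\mu$. Among the functions $g_{j\mu}$, choose a basis $g_1,\dots,g_r$ of their span. Then $r\ll1$.

Fix a derivation $\partial=a(x)\,d/dx$, with $a$ a non-zero polynomial, which preserves $\OO(C\setminus\{t_0\})$. As $h(t)$ is large, $x-x(t)$ is a local parameter at $t$ and $a(x(t))\neq0$. The Wronskian $\mathcal{W}=\det(\partial^{i-1}g_l)$ is non-zero. Every non-zero linear combination of $g_1,\dots,g_r$ has order at most $\ord_t\mathcal{W}+r-1$ at $t$.

The norm of $\mathcal{W}$ to $\qb[x]$ is a non-zero polynomial of degree $O(n)$ and height $O(H)$. It vanishes at $x(t)$ to order at least $\ord_t\mathcal{W}$. The heights of its roots, counted with multiplicity, have sum $O(H)$. Therefore
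\begin{equation}\label{zero} \kappa\,h(t)\ll H+h(t). \end{equation}

\medskip \noindent\textit{Step 5: comparison of heights.} By (\ref{rel}), the rational map $T\mapsto(G_j(T,y))_j$ to $\PP^m$ agrees with $T\mapsto(X_j(y+\varphi(T))^D)_j$. Evaluating at $t$, we see that the vector $(\delta_\kappa G_j(t,y))_j$ represents the point $(X_j(2y)^D)_j$. This point has height $4D\hh(y)+O(1)$.

On the other hand, the exponents $i$ in the basis $x^if_l$ are at most $d/e$. By Leibniz's rule and (F3), the vector of all $\delta_\kappa(x^if_l)(t)$ has height at most $d\,h(t)+O(n+(\kappa+1)h(t))$. The $G_j$ have height $O(H)$ and degree $2D$ in $y$. With (\ref{zero}), we obtain
\[ 4D\hh(y)\leq d\,h(t)+2D\hh(y)+O(H+h(t)). \]
Since $d\leq2Dn-\varepsilon n$, estimate (\ref{ner}) now gives
\[ \varepsilon n\,h(t)\ll n\sqrt{h(t)}+H+h(t). \]
For large $n$, this implies that $h(t)\ll1+h(W)/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{const}] We argue by induction on $\dim A$, the case $A=0$ being trivial. In case (2), there is nothing to prove if the generator of $\Gamma$ is constant. So in both cases we may assume that $\Gamma$ contains no constant of infinite order. Then $n$ is a positive definite quadratic form on $\Gamma$ modulo torsion. In particular, $\hh(\gamma(t_0))\ll n(\gamma)$ on $\Gamma$, and only finitely many $\gamma$ have $n(\gamma)$ below a given bound. Each $\gamma$ contributes finitely many $t$, so we may assume that $n=n(\gamma)$ is large.

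Let $(t,\gamma(t))\in\VV$. Write $\gamma=\varphi+a$, where $a=\gamma(t_0)$ and $\varphi\in M$. Let $W$ be a component of $\VV_t-a$ containing $\varphi(t)$. Its degree is bounded, and $h(W)\ll h(t)+n$ by (F1). We apply Proposition \ref{key}. In its second alternative, $h(t)\ll1+h(t)/n$, and so $h(t)$ is bounded.

In its first alternative, $(t,\gamma(t))$ lies in
\[ \VV^B=\{(T,w):w+B\subset\VV_T\} \]
for some $B$ in a fixed finite set. The set $\VV^B$ is closed, is contained in $\VV$, and is the preimage of a closed subset $\VV'\subset C\times A/B$. The graph of $\gamma$ modulo $B$ is not contained in $\VV'$. Moreover, $\VV'$ and the image of $\Gamma$ again satisfy (1) or (2). The induction hypothesis for $A/B$ bounds $h(t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mult}] For (1), apply Theorem \ref{const}(2) to the normalization of $C$ and the group generated by its map to $A$.

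For (2), it remains to show that $nC_1\not\subset C'$ for every component $C_1$ of $C$ and every $n>1$. Suppose the contrary. At a point of $C'$, one coordinate is the origin if and only if the other is. Since $C_1$ surjects onto the first factor, the set of abscissae of the non-zero $n$-torsion points of $E$ is stable under $x\mapsto1-x$. This set is non-empty, and its sum is $0$ because $x^3+x+1$ has no quadratic term. But a finite set stable under $x\mapsto1-x$ has mean $1/2$. This is a contradiction.
\end{proof}

\end{document}
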